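\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\SB}{\mathcal{B}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Hod}{\mathrm{Hod}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\area}{area}

\begin{document}

\baselineskip=15pt

\title[Hitchin invariants of flat connections]{Hitchin invariants of flat
connections and the growth of monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a compact Riemann surface of genus at least two, and let $\nabla$ be a semisimple
holomorphic connection on a vector bundle $E$ over $X$. Write $\nabla$ as the Chern connection of a
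metric of bounded curvature plus a form $\Phi$, and let $\theta$ be the Higgs field attached to
$\nabla$ by nonabelian Hodge theory. We show that $\tr(2\theta)^d$ and $\tr\Phi^d$ differ by
$O((1+\Vert\Phi\Vert)^{d-1})$. The exponent is optimal, the constant does not depend on $(E,\nabla)$,
and nothing is assumed about the spectral curve. For opers with any simple structure group, this gives
the higher rank counterparts of Dumas's estimates for projective structures, uniformly over the whole
space of opers. It also determines the order of growth of the monodromy near every point at infinity
of the de Rham moduli space.
\end{abstract}

\maketitle

\section{Introduction}

A linear differential equation on a Riemann surface has two spectral curves. One is read off from the
coefficients; it is approximate by nature, and has governed the WKB method since Liouville and Green.
The other depends only on the monodromy: one solves for the equivariant harmonic map, and takes the
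spectral curve of the resulting Higgs field \cite{Hi}, \cite{Do}, \cite{Co}. The second curve measures
the size of the monodromy, but two transcendental steps separate it from the equation. So one is led to ask:

\emph{To what precision do the coefficients of a flat connection determine the Hitchin invariants of
its harmonic bundle, and hence the size of its monodromy, uniformly as the connection goes to infinity?}

Throughout, $X$ is a compact connected Riemann surface of genus $g\geq 2$, with its hyperbolic metric.
For second order equations, that is for projective structures, uniform estimates are due to Dumas. In
the first of them the harmonic map takes its values in a tree.

\begin{theorem}[{\cite{Du1}, \cite{Du2}}]\label{thmDumas}
Consider a projective structure on $X$ with Schwarzian $\phi$. Let $\phi_F$ be the Hubbard--Masur
differential of its grafting lamination.
\begin{enumerate}
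\item $\Vert 2\phi+\phi_F\Vert_{L^1}\,\leq\, C(X)\,(1+\Vert\phi_F\Vert_{L^1}^{1/2})$.

\item In any affine embedding of the character variety, $\log(1+\Vert\mathrm{hol}(\phi)\Vert)$ is
comparable to $\Vert\phi\Vert^{1/2}$, up to additive and multiplicative constants.
\end{enumerate}
\end{theorem}

The proofs rest on three-dimensional hyperbolic geometry. In higher rank, the problem of generalizing
\cite{Du2} was taken up by Acosta \cite{Ac}, who treated rays of cyclic opers. Simpson studied the
monodromy of a pencil $\nabla_0+t\Phi$, first for diagonal $\Phi$ \cite{Si2} and then for general
$\Phi$ \cite{Si5}. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} proposed that such pencils should
have the same asymptotics as rays of Higgs bundles. Their conjecture on parallel transport was proved by
Mochizuki \cite{Mo} when the eigenvalues are generically distinct, and Sagman and Smillie \cite{SS}
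extended the local estimates for Hitchin's equations to arbitrary Higgs bundles. Families with nilpotent
leading term were studied by Schulz \cite{Sc}. To our knowledge, no estimate like those of Theorem
\ref{thmDumas} has appeared in rank three or more. The obstacle is the discriminant: turning
points collide, and whole sheets of the spectral curve come together, at unrelated rates.

We answer the question in every rank. Let $(E,\nabla)$ be a holomorphic vector bundle of rank $n$ on
$X$ with a holomorphic connection. A Hermitian metric $k$ on $E$ has a Chern connection
$D_k=\partial_k+\db$, with curvature $F_k$. The coefficients of $\nabla$, as seen by $k$, are the
$\End(E)$--valued $(1,0)$--form
$$\Phi_k\,=\,\nabla-\partial_k\, .$$
If $\Phi=\varphi\,dz$, we write $\tr\Phi^d$ for the section $\tr(\varphi^d)\,dz^d$ of $K_X^d$. When
$\nabla$ is semisimple, $\theta(\nabla)$ denotes the Higgs field of its harmonic bundle. Any harmonic
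bundle $(A,\theta)$ gives a twistor line of flat connections $A+\zeta^{-1}\theta+\zeta\theta^*$,
$\zeta\in\C^*$; the corresponding holomorphic connections are denoted by $(E_\zeta,\nabla_\zeta)$.

\begin{theorem}\label{Result}
Fix integers $n,d\geq 1$ and a number $M\geq 0$. There is a constant $C=C(X,n,d,M)$ with the following
properties.
\begin{enumerate}
\item For every semisimple $(E,\nabla)$ of rank $n$, and every metric $k$ on $E$ with
$\Vert F_k\Vert_\infty\leq M$,
$$\big\Vert\tr\,(2\theta(\nabla))^d-\tr\Phi_k^d\big\Vert_\infty\,\leq\,
C\,(1+\Vert\Phi_k\Vert_\infty)^{d-1}\, .$$

\item For every harmonic bundle $(A,\theta)$ of rank $n$, and every $0<|\zeta|\leq 1$,
$$\big\Vert\tr\,(2\theta(\nabla_\zeta))^d-(\zeta^{-1}+\overline\zeta)^d\tr\theta^d\big\Vert_\infty
\,\leq\, C\,(1+|\zeta|^{-1}\Vert\theta\Vert_\infty)^{d-1}\, .$$
\end{enumerate}
\end{theorem}

The exponent in (1) cannot be lowered, even in rank one. Indeed, for $\nabla=\partial+t\alpha$ on the
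trivial line bundle and $k=e^\psi$, one has $2\theta=t\alpha$ and $\Phi_k=t\alpha-\partial\psi$.

To measure monodromy, fix a finite symmetric set of generators of $\pi_1(X)$. If $\rho$ is the
monodromy representation of $\nabla$, put
$$\ell(\nabla)\,=\,\log\big(2+\max_\gamma|\tr\rho(\gamma)|\big)\, ,$$
where $\gamma$ runs over the words of length at most $n^2$ in the generators. These traces embed the
character variety in an affine space.

Now let $G$ be a simply connected simple complex group, with fundamental degrees $d_1,\ldots,d_r$, and
fix a square root of $K_X$. The $G$--opers $\nabla^q$ are parametrized by the points $q=(q_i)$ of the
Hitchin base $\SB=\bigoplus_i\mathrm{H}^0(X,K_X^{d_i})$. Put
$|q|=\max_i\Vert q_i\Vert_\infty^{1/d_i}$. Let $P_1,\ldots,P_r$ be the fundamental invariant
polynomials, normalized by the Kostant section as in Section \ref{secopers}.

\begin{theorem}\label{Opers}
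Let $V$ be a nontrivial representation of $G$, and $\nabla^q_V$ the connection associated to
$\nabla^q$ by $V$. There is a constant $C=C(X,G,V)$ such that the following hold.
\begin{enumerate}
\item $\Vert P_i(2\theta(\nabla^q))-q_i\Vert_\infty\,\leq\, C\,(1+|q|)^{d_i-1}$ for all $q\in\SB$ and
all $i$.

\item $C^{-1}(1+|q|)\,\leq\,\ell(\nabla^q_V)\,\leq\, C\,(1+|q|)$ for all $q\in\SB$.

\item The map $q\longmapsto (P_i(2\theta(\nabla^q)))_i$ from $\SB$ to itself is proper and of degree
one. In particular, every fiber of the Hitchin map contains the Higgs bundle of an oper.
\end{enumerate}
\end{theorem}

For $\mathrm{SL}_2$, the error in (1) has the same order as in Theorem \ref{thmDumas}(1), and (2) is
Theorem \ref{thmDumas}(2).

Finally, let $M_\Hod$ be the moduli space of semistable $\lambda$--connections $(\lambda,E,\mathcal D)$
of rank $n$ and degree zero. Its fiber over $\lambda=0$ is the moduli space of Higgs bundles, which
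contains the nilpotent cone $N$. Simpson's compactification of the de Rham moduli space is
$(M_\Hod\setminus N)/\C^*$ \cite{Si4}, so the next statement applies near every point at infinity.

\begin{theorem}\label{Boundary}
\mbox{}
\begin{enumerate}
\item The map $(\lambda,E,\mathcal D)\longmapsto\lambda^d\tr\,(2\theta(\lambda^{-1}\mathcal D))^d$,
defined for $\lambda\neq 0$, extends continuously to $M_\Hod$. Its value at a Higgs bundle $(E,\Phi)$
is $\tr\Phi^d$.

\item For every compact $\SK\subset M_\Hod\setminus N$ there is a constant $C$ such that
$$C^{-1}|\lambda|^{-1}\,\leq\,\ell(\lambda^{-1}\mathcal D)\,\leq\, C\,|\lambda|^{-1}$$
at all points of $\SK$ with $\lambda\neq 0$.
\end{enumerate}
\end{theorem}

These results concern the character as a whole. We make no claim about the asymptotics of the trace
along an individual loop.

The proof uses no WKB analysis. On a finite cover, $\theta$ preserves a flag of bounded degree, so the
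second fundamental forms of this flag are bounded in $L^2$. It follows that the curvature of the
harmonic metric on the flat bundle is bounded in a weak norm, over the entire moduli space (Section
\ref{secflags}). We then show that any two metrics with such a bound have comparable Chern connections
on half of $X$ (Section \ref{secmetric}). Holomorphicity carries the estimate to the other half. The
Chern--Weil formula and the functional calculus for two metrics are used as in Uhlenbeck--Yau \cite{UY}
and Simpson \cite{Si1}. The truncated test functions are borrowed from the theory of scalar elliptic
equations with measure data \cite{BG}.

\section{The harmonic bundle}

Pointwise norms are Hilbert--Schmidt norms, and the metric on the bundle is indicated by a subscript
when there is a choice. We write $\Vert\cdot\Vert_\infty$ and $\Vert\cdot\Vert_2$ for the supremum norm
and the $L^2$ norm. On $1$--forms the latter is conformally invariant. Until Section \ref{secopers},
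the letter $C$ denotes constants that depend only on $X$, $n$, $d$ and $M$, and on the chosen
generators where $\ell$ appears.

Since $\nabla+\db=D_k+\Phi_k$ is flat, every metric $k$ satisfies
\begin{equation}\label{flat}
\db\Phi_k\,=\,-F_k\, .
\end{equation}

A \emph{harmonic bundle} is a smooth vector bundle with a Hermitian metric $h$, a unitary connection
$A$, and an endomorphism-valued $(1,0)$--form $\theta$, such that
$$F_A+[\theta,\theta^*]\,=\,0\, ,\qquad d_A\theta\,=\,0\, .$$
For $\zeta\in\C^*$ the connection $\D_\zeta=A+\zeta^{-1}\theta+\zeta\theta^*$ is flat. Its $(0,1)$--part
defines $E_\zeta$, and its $(1,0)$--part is $\nabla_\zeta$. The Chern connection of $h$ on $E_\zeta$,
its curvature, and the coefficients of $\nabla_\zeta$ are
\begin{equation}\label{chern}
D_\zeta=A+\zeta\theta^*-\overline\zeta\theta\, ,\quad
F_\zeta=-(1+|\zeta|^2)[\theta,\theta^*]\, ,\quad
\Phi_h=(\zeta^{-1}+\overline\zeta)\,\theta\, .
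\end{equation}

By the theorem of Donaldson and Corlette \cite{Do}, \cite{Co}, every semisimple $(E,\nabla)$ equals
$(E_1,\nabla_1)$ for a harmonic bundle, unique up to isomorphism. The metric $h$ minimizes the energy
$\Vert\Phi_k\Vert_2^2$ among all metrics $k$ on $E$, and $\Phi_h=2\theta(\nabla)$.

The three lemmas of this section are standard.

\begin{lemma}\label{semisimple}
Each connection $\nabla_\zeta$ is semisimple.
\end{lemma}

\begin{proof}
Let $W$ be a $\D_\zeta$--invariant subbundle, and write everything in blocks for $W\oplus W^\perp$. Then
$A_{21}=-\zeta^{-1}\theta_{21}-\zeta\theta_{12}^*$ and $A_{12}=-A_{21}^*$. Integrating the trace of the
upper left block of $d_A\theta=0$ gives
$$0\,=\,\int_X\tr(A_{12}\wedge\theta_{21}+\theta_{12}\wedge A_{21})\, .$$
The right side is a nonzero multiple of $\Vert\theta_{21}\Vert_2^2+|\zeta|^2\Vert\theta_{12}\Vert_2^2$.
So all off-diagonal blocks vanish, and $W^\perp$ is invariant.
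\end{proof}

\begin{lemma}\label{subharmonic}
For every harmonic bundle, $\Vert\theta\Vert_\infty\leq C\Vert\theta\Vert_2$.
\end{lemma}

\begin{proof}
If $\theta=\varphi\,dz$ locally, the equations give the Bochner formula
$$\partial_z\partial_{\bar z}|\varphi|^2\,=\,|\partial_{A,z}\varphi|^2+|[\varphi,\varphi^*]|^2\, .$$
Thus $|\varphi|^2$ is subharmonic. Apply the mean value inequality in a fixed finite atlas.
\end{proof}

\begin{lemma}\label{size}
If $\nabla$ is semisimple and $\theta=\theta(\nabla)$, then
$$C^{-1}(1+\Vert\theta\Vert_\infty)\,\leq\,\ell(\nabla)\,\leq\, C\,(1+\Vert\theta\Vert_\infty)\, .$$
\end{lemma}

\begin{proof}
Since $A$ is unitary, transport along a path of length $L$ multiplies $h$--norms by at most
$\exp(CL\Vert\theta\Vert_\infty)$. This gives the upper bound.

Put $\ell=\ell(\nabla)\geq\log 2$. The tuple of matrices by which the generators act has a closed
conjugation orbit, so we may assume that it has minimal norm in its orbit. The minimal tuples form a
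closed cone, and their orbits are closed \cite{KN}. The traces of words of length at most $n^2$
generate the invariants \cite{Ra}, so they have no common zero on the unit sphere of this cone. By
homogeneity, the generators have norm at most $Ce^{\ell}$. Hence, for a base point $x_0$ of the
universal cover,
$$\Vert\rho(\gamma)\Vert\,\leq\,\exp\big(C\ell\,(1+\mathrm{dist}(x_0,\gamma x_0))\big)
\qquad(\gamma\in\pi_1(X))\, .$$
Let $r=(1+\mathrm{dist}^2)^{1/2}$ and $R=C'\ell$. For $C'$ large, the series
$$k_x(v,v)\,=\,\sum_{\gamma}e^{-R\,r(x,\gamma x_0)}\,|\rho(\gamma)^{-1}v|^2$$
converges with its derivatives, and defines a metric on the flat bundle. Its derivative along a unit
vector lies between $-Rk$ and $Rk$, so $|\Phi_k|_k\leq CR$. As $h$ minimizes the energy,
$\Vert\theta\Vert_2\leq C\ell$. Lemma \ref{subharmonic} finishes the proof.
\end{proof}

\section{Invariant flags}\label{secflags}

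\subsection{Bounding the second fundamental forms}

Fix a harmonic bundle $(A,\theta)$ of rank $n$. We use the same letters for its pullback to a branched
cover of $X$, where the same equations hold.

\begin{lemma}\label{flag}
There are a branched cover $\pi:Y\longrightarrow X$ of degree at most $n!$, and smooth self-adjoint
projectors $e_1,\ldots,e_n$ of the pulled back bundle, mutually orthogonal and of sum $1$, such that
$$\theta\,=\,\sum_j\lambda_je_j+\nu\, ,\qquad e_j\nu e_j=0\, ,\qquad
\Vert\nu\Vert_2+\sum_j\Vert d_Ae_j\Vert_2\,\leq\, C\, .$$
Here $\lambda_1,\ldots,\lambda_n$ are the eigenvalues of $\theta$. Some of the $e_j$ may be zero.
\end{lemma}

\begin{proof}
Let $Y$ be the compact Riemann surface whose function field is the splitting field of the
characteristic polynomial of $\theta$. The roots $\lambda_1,\ldots,\lambda_n$, repeated according to
multiplicity, are holomorphic sections of $\pi^*K_X$. Let $U$ be the pulled back bundle with the
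holomorphic structure $\db_A$. It has degree zero.

If $W\subset U$ is a $\theta$--invariant holomorphic subbundle, with orthogonal projector $p$, the
Chern--Weil formula \cite[Lemma 3.2]{Si1} reads
\begin{equation}\label{CW}
-\deg W\,=\,c\,\big(\Vert\db_Ap\Vert_2^2+\Vert[\theta,p]\Vert_2^2\big)\, ,
\end{equation}
with a universal constant $c>0$. In particular, every $\theta$--invariant subsheaf of $U$ has degree at
most zero.

Let $U_j$ be the kernel of
$$(\theta-\lambda_1)\cdots(\theta-\lambda_j)\,:\,U\,\longrightarrow\, U\otimes\pi^*K_X^j\, .$$
These are $\theta$--invariant subbundles, with $0=U_0\subset U_1\subset\cdots\subset U_n=U$, and
$\theta$ acts on $U_j/U_{j-1}$ as the scalar $\lambda_j$. The sheaf $(U/U_j)\otimes\pi^*K_X^{-j}$ is
isomorphic to a $\theta$--invariant subsheaf of $U$. Therefore
$$-\deg U_j\,=\,\deg(U/U_j)\,\leq\, n^2\,n!\,(2g-2)\, .$$

Let $p_j$ be the orthogonal projector onto $U_j$, and $e_j=p_j-p_{j-1}$. By \eqref{CW}, the norms
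$\Vert\db_Ae_j\Vert_2$ and $\Vert[\theta,e_j]\Vert_2$ are at most $C$. As $e_j$ is self-adjoint, the same
is true of $\Vert d_Ae_j\Vert_2$. Finally, $e_j\theta e_j=\lambda_je_j$, and
$\nu=\sum_{i\neq j}e_i\theta e_j=\sum_{i\neq j}e_i[\theta,e_j]$.
\end{proof}

By Newton's identities, $|\lambda_j|\leq C\max_{d\leq n}|\tr\theta^d|^{1/d}$. So Lemmas
\ref{subharmonic} and \ref{flag} give the following form of a well-known estimate of Simpson:
\begin{equation}\label{radius}
\Vert\theta\Vert_\infty\,\leq\, C\,\Big(1+\max_{1\leq d\leq n}\Vert\tr\theta^d\Vert_\infty^{1/d}\Big)\, .
\end{equation}

\subsection{A weak bound on the curvature}

Call a metric $k$ on a holomorphic bundle $E$ over $X$ \emph{$M$--moderate} if
\begin{equation}\label{moderate}
\Big|\int_X\tr(uF_k)\Big|\,\leq\, M\,\big(\Vert u\Vert_\infty+\Vert D_ku\Vert_2\big)
\end{equation}
for every smooth section $u$ of $\End(E)$, all norms being those of $k$. A metric with
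$\Vert F_k\Vert_\infty\leq M$ is $(M\area X)$--moderate. The curvature of harmonic metrics is not
bounded over the moduli space, but we have the following substitute.

\begin{proposition}\label{propmoderate}
There is a constant $M_0=M_0(X,n)$ such that, for every harmonic bundle of rank $n$ and every
$0<|\zeta|\leq 1$, the metric $h$ on $E_\zeta$ is $M_0$--moderate.
\end{proposition}

\begin{proof}
The cover in Lemma \ref{flag} has bounded degree, so it suffices to prove \eqref{moderate} on $Y$. Write
$D=D_\zeta$ and $F=F_\zeta$. We have $[\theta,e_j]=[\nu,e_j]$ and $[\theta^*,e_j]=[\nu^*,e_j]$. So
\eqref{chern} and Lemma \ref{flag} give $\Vert De_j\Vert_2\leq C$. Now split the curvature as
$$F\,=\,\sum_je_jFe_j+\sum_j[F,e_j]\,e_j\, .$$

Put $\Lambda=\sum_j\lambda_je_j$. Then $[\Lambda,\Lambda^*]=0$, while $[\Lambda,\nu^*]$ and
$[\nu,\Lambda^*]$ have no diagonal blocks. Hence
$$e_jFe_j\,=\,-(1+|\zeta|^2)\,e_j[\nu,\nu^*]e_j\, .$$
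The first sum is thus bounded in $L^1$, and contributes at most $C\Vert u\Vert_\infty$ to
\eqref{moderate}.

For the second sum we use $[F,e_j]=D(De_j)$ and Stokes' theorem:
$$\int_Y\tr\big(u\,[F,e_j]\,e_j\big)\,=\,-\int_Y\tr\big(D(e_ju)\wedge De_j\big)\, .$$
The absolute value of this is at most
$C\big(\Vert u\Vert_\infty\Vert De_j\Vert_2^2+\Vert Du\Vert_2\Vert De_j\Vert_2\big)$.
\end{proof}

\section{Changing the metric}\label{secmetric}

Two moderate metrics on the same bundle can be arbitrarily far apart. We do not try to bound the
difference of their Chern connections in either metric. Instead we split it in two, and measure each
piece with a different metric.

\begin{proposition}\label{compare}
Let $h$ and $k$ be $M$--moderate metrics on a holomorphic bundle $E$ of rank $n$. There is a measurable
set $S\subset X$, with $\area S\geq\frac12\area X$, at each point of which
$$\partial_h-\partial_k\,=\,b+b'\, ,\qquad |b|_k+|b'|_h\,\leq\, C\, ,$$
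for some $\End(E)$--valued $(1,0)$--covectors $b$ and $b'$.
\end{proposition}

\subsection{An energy estimate}

Write $h(v,w)=k(e^\sigma v,w)$. The endomorphism $\sigma$ is self-adjoint for both metrics, and
$$B\,:=\,\partial_h-\partial_k\,=\,e^{-\sigma}\partial_ke^{\sigma}\, ,\qquad F_h-F_k\,=\,\db B\, .$$
The eigenvalues $\sigma_1\leq\cdots\leq\sigma_n$ of $\sigma$ are Lipschitz functions on $X$. Put
$\delta_{ij}=\sigma_i-\sigma_j$.

At a given point, choose a $k$--orthonormal eigenbasis of $\sigma$ and a unit $(1,0)$--covector, and
let $(x_{ij})$ be the matrix of $\partial_k\sigma$. In this basis an endomorphism $T$ has
$$|T|_k^2=\sum|T_{ij}|^2\, ,\qquad |T|_h^2=\sum e^{\delta_{ij}}|T_{ij}|^2\, .$$
If $\chi:\R\longrightarrow\R$ is smooth, then so is $\chi(\sigma)$, and the formula for the derivative of
a function of a Hermitian matrix gives
$$\big(\partial_k\chi(\sigma)\big)_{ij}\,=\,\chi_{ij}\,x_{ij}\, ,\qquad
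\chi_{ij}\,=\,\frac{\chi(\sigma_i)-\chi(\sigma_j)}{\sigma_i-\sigma_j}\, .$$
Here $\chi_{ij}=\chi'(\sigma_i)$ if $\sigma_i=\sigma_j$. For the exponential function, this says
$$B_{ij}\,=\,w(\delta_{ij})\,x_{ij}\, ,\qquad w(\delta)\,=\,\frac{1-e^{-\delta}}{\delta}\,>\,0\, ,
\qquad w(0)=1\, .$$
For $\delta\geq 0$ one has $(1+\delta)^{-1}\leq w(\delta)\leq\min(1,\delta^{-1})$ and $w(-\delta)\geq1$.
Moreover $e^\delta w(\delta)=w(-\delta)$. Consequently, for all real $\delta$,
\begin{equation}\label{w}
\max(1,e^{-\delta})\,\leq\,(1+|\delta|)\,w(\delta)\, .
\end{equation}

\begin{lemma}\label{energy}
Let $L\geq 1$, and assume that $0\leq\chi\leq L$ and $0\leq\chi'\leq 1$. Then the nonnegative function
$$J\,=\,\sum_{i,j}\chi_{ij}\,w(\delta_{ij})\,|x_{ij}|^2$$
satisfies $\int_XJ\leq CL$, where $C$ does not depend on $\chi$ or $L$.
\end{lemma}

\begin{proof}
Put $u=\chi(\sigma)$. It is self-adjoint for both metrics, and its norm in either of them is at most
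$\sqrt n\,L$. The form $\db u$ is the $k$--adjoint of $\partial_ku$, so its $(j,i)$ entry is
$\chi_{ij}\overline{x}_{ij}$. Thus $\tr(\db u\wedge B)$ is a fixed nonzero multiple of $J$ times the area
form; in particular $J$ does not depend on the eigenbasis. By Stokes' theorem,
\begin{equation}\label{stokes}
\int_XJ\,\leq\, C\,\Big|\int_X\tr\big(u(F_h-F_k)\big)\Big|\, .
\end{equation}

Since $u$ is self-adjoint for both metrics,
\begin{align*}
|D_ku|_k^2\,&=\,2|\db u|_k^2\,=\,2\sum\chi_{ij}^2|x_{ij}|^2\, ,\\
|D_hu|_h^2\,&=\,2|\db u|_h^2\,=\,2\sum\chi_{ij}^2e^{-\delta_{ij}}|x_{ij}|^2\, .
\end{align*}
We have $\chi_{ij}(1+|\delta_{ij}|)\leq 1+L\leq 2L$. So, by \eqref{w}, both expressions are at most
$4LJ$. Applying \eqref{moderate} to each of the two terms in \eqref{stokes}, we obtain
$$\int_XJ\,\leq\, CL+C\,\Big(L\int_XJ\Big)^{1/2}\, ,$$
and the lemma follows.
\end{proof}

\subsection{Choosing the test function}

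\begin{proof}[Proof of Proposition \ref{compare}]
Let $m_i$ be a median of $\sigma_i$ for the area measure, and let $R\geq 1$. Choose a smooth function
$\chi$ with $0\leq\chi'\leq 1$ and $0\leq\chi\leq n(2R+4)$, such that $\chi'=1$ on each of the intervals
$[m_i-R-1,\,m_i+R+1]$. Lemma \ref{energy} gives $\int_XJ\leq CR$, with $C$ independent of $R$.

We first show that each $\sigma_i$ stays near its median. At a point where $\sigma_i$ is
differentiable, its derivative along a real vector $v$ is an eigenvalue of the compression of
$D_{k,v}\sigma$ to the $\sigma_i$--eigenspace. Therefore
$$|d\sigma_i|^2\,\leq\, C\sum_{\sigma_j=\sigma_l=\sigma_i}|x_{jl}|^2$$
almost everywhere. Where $|\sigma_i-m_i|\leq R$, the terms of this sum occur in $J$ with coefficient
$1$. So the Lipschitz function
$$\tau_i\,=\,\max\big(-R,\,\min(R,\,\sigma_i-m_i)\big)$$
satisfies $|d\tau_i|^2\leq CJ$ almost everywhere. It has median zero, so the Poincar\'e inequality gives
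$\int_X\tau_i^2\leq CR$. Hence
$$\area\{|\sigma_i-m_i|>R\}\,\leq\, C/R\, .$$
We now fix $R$, depending only on $X$, $n$ and $M$, so that the set
$$S_0\,=\,\{\,|\sigma_i-m_i|\leq R\ \text{ for all } i\,\}$$
has at least three quarters of the area of $X$.

At a point of $S_0$, we have $\chi'=1$ on each interval $[\sigma_i-1,\sigma_i+1]$. This implies
\begin{equation}\label{lower}
\chi_{ij}\,\geq\,\min(1,|\delta_{ij}|^{-1})\,\geq\, w(|\delta_{ij}|)\, .
\end{equation}
Let $b$ consist of the entries $B_{ij}$ with $\delta_{ij}\geq 0$, and $b'$ of those with
$\delta_{ij}<0$. From $e^\delta w(\delta)=w(-\delta)$ and \eqref{lower},
$$|b|_k^2+|b'|_h^2\,=\,\sum_{i,j}w(|\delta_{ij}|)\,w(\delta_{ij})\,|x_{ij}|^2\,\leq\, J
\qquad\text{on } S_0\, .$$
By Chebyshev's inequality, $J\leq C$ outside a set of area at most $\frac14\area X$. Removing this set
from $S_0$ gives $S$.
\end{proof}

\section{Hitchin invariants}

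\subsection{From half of the surface to all of it}

\begin{lemma}\label{remez}
If $\eta$ is a smooth section of $K_X^d$, and $S\subset X$ has at least half the area of $X$, then
$$\Vert\eta\Vert_\infty\,\leq\, C\,\big(\sup\nolimits_S|\eta|+\Vert\db\eta\Vert_\infty\big)\, .$$
\end{lemma}

\begin{proof}
By the elliptic estimate for $\db$ in $L^p$, with $p>2$, we can write $\eta=\eta_0+\eta_1$, where
$\eta_0$ is holomorphic and $\Vert\eta_1\Vert_\infty\leq C\Vert\db\eta\Vert_\infty$. So it is enough to
treat holomorphic sections. If the estimate failed for them, there would be holomorphic sections
$\eta_j$ of norm one with $\area\{|\eta_j|\leq 1/j\}\geq\frac12\area X$. A subsequence would converge to
a nonzero holomorphic section that vanishes on a set of positive area. This is absurd.
\end{proof}

We can now prove Theorem \ref{Result}, in a form that contains both of its parts.

\begin{theorem}\label{general}
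Let $(E,\nabla)$ be semisimple of rank $n$, let $k$ be an $M$--moderate metric on $E$, and put
$t=1+\Vert\Phi_k\Vert_\infty$. Assume that
\begin{equation}\label{almosthol}
\Vert\db\tr\Phi_k^d\Vert_\infty\,\leq\, M\,d\,t^{d-1}\qquad\text{for all } d\geq 1\, .
\end{equation}
Then $\theta=\theta(\nabla)$ satisfies
$$\Vert\theta\Vert_\infty\,\leq\, Ct\, ,\qquad
\big\Vert\tr(2\theta)^d-\tr\Phi_k^d\big\Vert_\infty\,\leq\, Ct^{d-1}\, .$$
\end{theorem}

\begin{proof}
Let $h$ be the harmonic metric, and put $T=t+\Vert\theta\Vert_\infty$, where $\theta$ is measured by $h$.
By Proposition \ref{propmoderate} with $\zeta=1$, both $h$ and $k$ are $\max(M,M_0)$--moderate. We have
$\Phi_k-2\theta=\partial_h-\partial_k$. So on the set $S$ of Proposition \ref{compare},
$$\Phi_k-b\,=\,2\theta+b'\, .$$
Take the trace of the $d$-th power of each side. A trace does not depend on a metric, so we may expand
and estimate the left side using $k$, and the right side using $h$. This gives
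$$|\tr\Phi_k^d-\tr(2\theta)^d|\,\leq\, CT^{d-1}\qquad\text{on } S\, .$$
The differential $\tr\theta^d$ is holomorphic. So \eqref{almosthol} and Lemma \ref{remez} yield
\begin{equation}\label{withT}
\big\Vert\tr\Phi_k^d-\tr(2\theta)^d\big\Vert_\infty\,\leq\, CT^{d-1}\, .
\end{equation}
Inserting \eqref{withT} for $d=1,\ldots,n$ into \eqref{radius}, we get $T\leq Ct+CT^{1-1/n}$. Hence
$T\leq Ct$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Result}]
In case (1), the metric $k$ is moderate. By \eqref{flat} we have
$\db\tr\Phi_k^d=-d\,\tr(\Phi_k^{d-1}F_k)$, so \eqref{almosthol} holds after multiplying $M$ by a constant
depending on $n$.

In case (2), $\nabla_\zeta$ is semisimple by Lemma \ref{semisimple}. Take for $k$ the metric of the given
harmonic bundle. It is $M_0$--moderate on $E_\zeta$ by Proposition \ref{propmoderate}. By \eqref{chern},
$\Phi_k=(\zeta^{-1}+\overline\zeta)\theta$. Thus $\tr\Phi_k^d$ is holomorphic, and
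$t\leq 1+2|\zeta|^{-1}\Vert\theta\Vert_\infty$.
\end{proof}

\subsection{Opers}\label{secopers}

Constants may now depend on $G$ and on its representations. We recall the description of opers in
\cite{BD} and \cite{DF}. Let $(e,\varrho,f)$ be a principal triple in the Lie algebra $\mathfrak g$, with
$[\varrho,e]=e$ and $[\varrho,f]=-f$. Let $v_1,\ldots,v_r$ be a basis of the centralizer of $e$, with
$[\varrho,v_i]=(d_i-1)v_i$. By Kostant's theorem there are invariant polynomials $P_i$, homogeneous of
degree $d_i$, such that $P_i(f+\sum_jy_jv_j)=y_i$.

A representation $V$ of $G$ is the sum of the eigenspaces $V_m$ of $\varrho$. The bundle
$\bigoplus_mV_m\otimes K_X^m$ carries the uniformizing harmonic bundle. Its metric $k_0$ and its
connection $A_0$ are induced by the hyperbolic metric, and respect the grading. Its Higgs field is $f$,
which lowers $m$ by one. We write $f^*$ for the $k_0$--adjoint of $f$. In the representation $V$, the oper
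$\nabla^q$ is the flat connection
$$A_0+f^*+\Phi_q\, ,\qquad \Phi_q\,=\,f+\sum_iq_iv_i\, .$$
The monodromy of an oper lies in no proper parabolic subgroup \cite[3.1.5]{BD}. So it has a harmonic
reduction \cite{Co}, with Higgs field $\theta=\theta(\nabla^q)$. In each representation, $\nabla_V^q$ is
semisimple and its Higgs field is the image $\theta_V$ of $\theta$.

\begin{proof}[Proof of Theorem \ref{Opers}]
Put $t=1+|q|$, and let $k$ be the metric equal to $t^{-2m}k_0$ on $V_m\otimes K_X^m$. If an operator
raises $m$ by $j$, then its $k$--norm is $t^{-j}$ times its $k_0$--norm. Hence $|f|_k\leq Ct$ and
$|\Phi_q|_k\leq Ct$. The $k$--adjoint of $f^*$ is $t^{-2}f$, and $A_0$ is unitary for $k$. Therefore
$$D_k=A_0+f^*-t^{-2}f\, ,\quad F_k=-(1+t^{-2})[f,f^*]\, ,\quad \Phi_k=\Phi_q+t^{-2}f\, .$$
The curvature $F_k$ preserves the grading, so it is bounded independently of $q$. Theorem \ref{general}
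now gives, for every representation $V$,
\begin{equation}\label{operV}
\Vert\theta_V\Vert_\infty\,\leq\, Ct\, ,\qquad
\big\Vert\tr_V(2\theta)^d-\tr_V\Phi_q^d\big\Vert_\infty\,\leq\, Ct^{d-1}\, .
\end{equation}
By Chevalley's theorem, every homogeneous invariant polynomial of degree $d$ on $\mathfrak g$ is a
linear combination of functions $x\longmapsto\tr_Vx^d$ \cite[VIII, \S 8, Th\'eor\`eme 1]{Bo}. Since
$P_i(\Phi_q)=q_i$, this proves (1).

As $\mathfrak g$ is simple, $|\theta|\leq C|\theta_V|$ for a nontrivial $V$. So (1) gives
$$\Vert q_i\Vert_\infty\,\leq\, C\Vert\theta_V\Vert_\infty^{d_i}+Ct^{d_i-1}$$
for all $i$, and therefore $t\leq C(1+\Vert\theta_V\Vert_\infty)$. With \eqref{operV} and Lemma
\ref{size}, this proves (2).

Let $H$ be the map in (3). It is continuous, because the nonabelian Hodge correspondence is a
homeomorphism \cite[II, Theorem 7.18]{Si3}. Put $H_s(q)=q+s(H(q)-q)$, for $0\leq s\leq 1$. If
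$\Vert q_i\Vert_\infty=|q|^{d_i}$, then (1) shows that the $i$-th component of $H_s(q)$ has norm at least
$|q|^{d_i}-C(1+|q|)^{d_i-1}$. So $H_s$ is a proper homotopy from the identity to $H$. Thus $H$ is proper
of degree one, and in particular surjective.
\end{proof}

\subsection{The divisor at infinity}

We use two facts about $M_\Hod$. First, it is the good quotient by $\mathrm{GL}_n$ of a quasi-projective
scheme $R_\Hod$ of framed $\lambda$--connections. This scheme carries a universal family, and its closed
orbits are those of the polystable objects \cite[I, Theorem 4.10]{Si3}, \cite[\S 4]{Si4}. For
$\lambda\neq 0$, polystable means semisimple. Second, an affine good quotient restricts to a proper
surjection on the set of minimal vectors \cite{Ne}. Together these show that every compact subset of
$M_\Hod$ is the image of a compact subset of $R_\Hod$ whose points have closed orbits.

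\begin{proof}[Proof of Theorem \ref{Boundary}]
Let $\SK\subset M_\Hod$ be compact, and let $\widetilde\SK\subset R_\Hod$ be such a lift. By a partition
of unity, choose metrics $k_s$ on the bundles $E_s$, for $s\in\widetilde\SK$, which depend continuously
on $s$ together with their derivatives along $X$. Their curvatures are uniformly bounded. The form
$$\Theta_s\,=\,\mathcal D_s-\lambda\,\partial_{k_s}$$
depends continuously on $s$, and it is the Higgs field when $\lambda=0$. When $\lambda\neq 0$, the
connection $\lambda^{-1}\mathcal D_s$ has $\Phi_{k_s}=\lambda^{-1}\Theta_s$. So, by Theorem
\ref{general}, its Higgs field $\theta_s$ satisfies
\begin{equation}\label{hod}
|\lambda|\,\Vert\theta_s\Vert_\infty\,\leq\, C\, ,\qquad
\big\Vert\lambda^d\tr(2\theta_s)^d-\tr\Theta_s^d\big\Vert_\infty\,\leq\, C\,|\lambda|\, ,
\end{equation}
with $C$ depending on $\SK$ and $d$.

Away from $\lambda=0$, the continuity in (1) is that of the nonabelian Hodge correspondence. If a
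sequence in $M_\Hod$ converges to a Higgs bundle $(E,\Phi)$, take for $\SK$ the sequence together with
its limit. Every subsequence of a sequence of lifts has a further subsequence which converges to a point
over $(E,\Phi)$. Along it $\tr\Theta_s^d$ tends to $\tr\Phi^d$, so \eqref{hod} proves (1).

Now assume that $\SK$ is disjoint from $N$. The maps in (1), for $d=1,\ldots,n$, have no common zero on
$\SK\cap\{\lambda=0\}$. By compactness, $|\lambda|\,\Vert\theta_s\Vert_\infty$ is bounded below by a
positive constant when $|\lambda|$ is small. It is bounded above by \eqref{hod}. Lemma \ref{size} then
gives (2) for small $|\lambda|$. On the rest of $\SK$, both $\ell$ and $|\lambda|$ lie between two positive
constants.
\end{proof}

We end with the connections on a fixed bundle. Recall that a bundle is \emph{very stable} if it has no
nonzero nilpotent Higgs field.

\begin{corollary}
Let $E$ be a stable bundle of rank $n$ and degree zero, with its unitary flat connection $\nabla_0$. If
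$E$ is very stable, then $\ell(\nabla_0+\Phi)$ is comparable to $1+\Vert\Phi\Vert_\infty$, uniformly in
$\Phi\in\mathrm{H}^0(X,\End(E)\otimes K_X)$. If $E$ is not very stable, this fails: for nilpotent $\Phi$,
$$\ell(\nabla_0+\Phi)\,\leq\, C\,(1+\Vert\Phi\Vert_\infty)^{1-1/n}\, .$$
\end{corollary}

\begin{proof}
An invariant subbundle has degree zero, so every connection on $E$ is irreducible. Apply Theorem
\ref{general} to the flat metric $k$, for which $\Phi_k=\Phi$. If $E$ is very stable, then
$\max_{d\leq n}\Vert\tr\Phi^d\Vert_\infty^{1/d}$ is comparable to $\Vert\Phi\Vert_\infty$, by homogeneity.
So $1+\Vert\theta\Vert_\infty$ is comparable to $1+\Vert\Phi\Vert_\infty$. If $\Phi$ is nilpotent, then all
$\tr\Phi^d$ vanish, and \eqref{radius} gives
$\Vert\theta\Vert_\infty\leq C(1+\Vert\Phi\Vert_\infty)^{1-1/n}$. In both cases Lemma \ref{size}
concludes the proof.
\end{proof}

\end{document}
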